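\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\dRic}{\delta\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\noindent\textbf{Proof}. }
\newcommand{\fin}{\hfill$\diamondsuit$\medskip}

\begin{document}
\title{Mode stability of gravitational and electromagnetic fields\\ in the 5D Myers-Perry metric}
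\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the linearized Einstein equations and the Maxwell equations outside a five-dimensional Myers-Perry black hole. We prove that, for all non-extreme values of the two angular momenta, every exponentially growing mode is pure gauge. When the angular momenta are non-zero and of unequal magnitude, we also exclude gravitational modes of non-zero real frequency. The proof has two steps. First, a gauge built from the Killing-Yano tensor shows that any physical mode produces a solution of one scalar radial equation. Second, by continuing this equation to the complex domain, we show that a growing mode can neither reach the real axis nor escape to infinity when the rotation is switched off.
\end{abstract}

\section{Introduction}

Higher-dimensional gravity admits many stationary black holes \cite{ER}, and a central problem is to decide which of them are stable. The rotating solutions of Myers and Perry \cite{MP} are the natural candidates. In six or more dimensions, numerical work shows that they become unstable when they spin fast enough \cite{DFMSE, DHS}. In five dimensions, the whole non-extreme family is conjectured to be stable (see \cite[Section 1.4]{Mar}). The first thing to establish is the absence of growing modes, which for the Kerr metric is Whiting's theorem \cite{Wh}. The evidence for it consists of the static case \cite{IK}, of certain modes when the two spins are equal \cite{MS}, and of the numerical spectra of \cite{DHS}, which did not confirm an instability reported in \cite{SY}.

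Rigorous results for arbitrary rotation have so far concerned fields of spin $\frac12$ and $0$. Daud\'e and Kamran \cite{DK} proved local energy decay for Dirac fields. For scalar waves, Cveti\v{c}, Pope, Whiting and Zhang \cite{CPWZ} excluded growing modes, Giorgi and Grassi \cite{GG} excluded real frequencies, and Peters \cite{Pe} studied the late-time asymptotics. For Maxwell fields, a separable ansatz was found in \cite{Lu1, FKKS}, and decay is known in the static case \cite{Mar}. For gravitational perturbations, separation of variables is very recent. After special sectors were treated by Lunin \cite{Lu2} and Santos \cite{Sa}, Zhao and Lyu \cite{ZL} separated the equations for two non-zero spins of unequal magnitude.

In this paper, we prove mode stability for the Einstein and Maxwell equations in the full non-extreme range. To our knowledge, this was open for both. We write the metric as
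\begin{equation}
\begin{split}
 g={}&-dt^2+\frac{\Sigma r^2}{\Delta}dr^2+\Sigma\,d\theta^2+(r^2+a^2)\sin^2\theta\,d\varphi^2+(r^2+b^2)\cos^2\theta\,d\psi^2\\
 &+\frac{\mu}{\Sigma}\big(dt-a\sin^2\theta\,d\varphi-b\cos^2\theta\,d\psi\big)^2,
\end{split}
\end{equation}
where $\Sigma=r^2+p^2$, $p^2=a^2\cos^2\theta+b^2\sin^2\theta$ and $\Delta=(r^2+a^2)(r^2+b^2)-\mu r^2$. The black hole is non-extreme when $|a|+|b|<\sqrt\mu$. As a polynomial in $u=r^2$, $\Delta$ then has two roots $0\le u_-<u_+=r_+^2$. We denote by $\mathcal M$ the region $\{r>r_+\}$ with the future event horizon attached by means of ingoing coordinates.

Let $\sigma\ne0$, $\Re\sigma\ge0$ and $m_1,m_2\in\mathbb Z$. A \emph{mode} is a smooth complex tensor field on $\mathcal M$ on which the Lie derivatives along $\partial_t,\partial_\varphi,\partial_\psi$ act as $\sigma,im_1,im_2$, and whose Cartesian components on $\{t=0\}$ behave as follows for large $r$.
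\begin{itemize}
\item If $\Re\sigma>0$ (a \emph{growing} mode), they are polynomially bounded, and so are their derivatives.
\item If $\Re\sigma=0$ (a mode of \emph{real frequency} $\omega=i\sigma$), they are outgoing, that is equal to $e^{-\sigma r}$ times symbols of some order.
\end{itemize}
Our main result is

\begin{thm}\label{Main}
Let $|a|+|b|<\sqrt\mu$.

1) Every growing mode $\gamma$ solving the linearized Einstein equations $\dRic(\gamma)=0$ is pure gauge: $\gamma=\mathcal L_Xg$ for a mode $X$. Every growing mode solving the Maxwell equations for a potential is the differential of a scalar mode.

2) If $ab(a^2-b^2)\neq0$, the assertion about $\gamma$ also holds at all non-zero real frequencies.
\end{thm}

No separated form is assumed for $\gamma$, and all polarizations and azimuthal numbers are included. Hence no non-extreme five-dimensional Myers-Perry black hole has an ultraspinning, bar-mode or superradiant mode instability. We do not treat stationary perturbations, real frequencies when $ab(a^2-b^2)=0$, or decay in time.

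The proof rests on the following ideas. Firstly, the Killing-Yano three-form defines a first order symmetry operator $L$ of the linearized Einstein equations. This operator is due to Michishita \cite{Mi}, see also \cite{THY, GK}. We find a gauge, reached by a differential operator, in which $L$ becomes a magnetic curl operator on each of two three-dimensional spaces, one angular and one radial. Every physical mode then yields a non-zero solution of the scalar equation (\ref{Master}). We claim no priority for separability itself. Our derivation does not use \cite{ZL}, and we have not compared the two sets of equations.

Secondly, real frequencies are excluded by continuing the outgoing solution in the complex $u$-plane, past both horizons, to $u=-\infty$. The conserved flux vanishes there, and this forces on it the wrong sign between the horizons. This argument replaces Whiting's transformation. It is in the spirit of the monodromy approach of \cite{CLMR} and of the hidden spectral symmetries of \cite{CT, GG}.

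Thirdly, we show that growing modes stay away from $\sigma=0$ and $\sigma=\infty$, and we deform $(a,b)$ to $(0,0)$. Continuity in the rotation parameter is a familiar device for the Kerr metric \cite{DRS, AMPW}. Besides classical facts on ODEs, we quote two inputs: the Fredholm theory of wave operators on black holes, and the stability of the static solution \cite{IK, KI}.

The paper is arranged as follows. Section \ref{Equations} contains the gauge and the reduction to the radial equation. Section \ref{Radial} studies this equation at real, low and high frequencies. In Section \ref{Deformation}, we recall the Fredholm theory and prove Theorem \ref{Main}. The three-dimensional computations are collected in Appendix \ref{Calculus}.

\section{The linearized Einstein equations in the 5D Myers-Perry metric}\label{Equations}

\subsection{Null frame formalism}

Assume in this subsection that $ab(a^2-b^2)\ne0$. Set $c=ab$, $x=r$, $y=ip$, so that $\Sigma=x^2-y^2$, and introduce the Killing fields
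$$
\xi=\partial_t,\qquad \xi'=(a^2+b^2)\partial_t+a\partial_\varphi+b\partial_\psi,\qquad \eta=c\,\partial_t+b\partial_\varphi+a\partial_\psi .
$$
The letter $z$ stands for either $x$ or $y$. We put $q=a^2+b^2-\mu$ if $z=x$, $q=a^2+b^2$ if $z=y$, and
$$
Q=z^2+q+\frac{c^2}{z^2},\qquad \K=z^2\xi+\xi'+\frac{c}{z^2}\eta,\qquad A_\pm=\pm\partial_z+\frac{\K}{Q}.
$$
Each formula involving $A_+$ has a mirror image obtained by $z\to-z$, $A_+\leftrightarrow A_-$, which we use without further comment. Let $\D_z$ be the complex distribution spanned by $A_+,A_-,\eta$. We equip it with a metric $\bg$ and a volume form $\epsilon$ whose only non-zero components are
$$
\bg(A_+,A_-)=\frac2Q,\qquad \bg(\eta,\eta)=-z^2,\qquad \epsilon(A_+,A_-,\eta)=-\frac{2z}{Q}.
$$
The separated form of the inverse metric (see \cite{Wu}) then reads
\begin{equation}\label{Inverse}
 \Sigma\,g^{-1}=\bg_y^{-1}-\bg_x^{-1}.
\end{equation}
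In the frame formed by $\eta$ and the four vectors $A_\pm$, the only non-zero brackets are $Q[A_-,A_+]=Q'(A_++A_-)+4cz^{-3}\eta-4z\xi$. Koszul's formula gives, for sections $X,Y$ of $\D_z$,
\begin{equation}\label{Gauss}
 \nabla_XY=D_XY-\bg(X,Y)\,\mathsf n-\epsilon(X,Y,\eta)\,\xi,\qquad \mathsf n=\Sigma^{-1}\big(xQ_x\partial_x-yQ_y\partial_y\big),
\end{equation}
where $Q_x,Q_y$ are the two functions $Q$, and $D$ is the metric connection on $\D_z$ defined by
\begin{equation}\label{Conn}
 D_{A_+}A_+=0,\quad D_{A_+}\eta=D_\eta A_+=\frac{\eta-cA_+}{z},\quad QD_{A_-}A_+=Q'A_++\frac{2c}{z^3}\eta,\quad D_\eta\eta=-zQ\partial_z .
\end{equation}

We use capital indices on $\mathcal M$, and indices $i,l,m,n$, moved with $\bg$, on $\D_z$. The principal two-form \cite{FK, Wu}
$$
h=-\tfrac12\,d\big[(r^2-p^2)dt-a(r^2+a^2)\sin^2\theta\,d\varphi-b(r^2+b^2)\cos^2\theta\,d\psi\big]
$$
is smooth on $\mathcal M$ for all $a,b$ and satisfies $\nabla_Ih_{JK}=g_{IJ}\xi_K-g_{IK}\xi_J$. Writing $h(X,Y)=g(hX,Y)$, we have $hA_\pm=\pm zA_\pm$ and $h\eta=0$. Its Hodge dual $f$ is a Killing-Yano three-form, which we normalize by
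\begin{equation}\label{fh}
 f(hX,Y,Z)=g(X,Y)g(\eta,Z)-g(X,Z)g(\eta,Y).
\end{equation}
Evaluating on the frame, we find for every two-tensor $P$
\begin{equation}\label{fP}
 f_i{}^{KM}P_{KM}=\epsilon_i{}^{lm}P_{lm}+\eta_i\,h^{KM}P_{KM}.
\end{equation}

\subsection{The gauge adapted to the Killing-Yano tensor}

The results of this subsection hold for all $a,b$. Let $T=\mathcal L_\xi$ and $\Sy X=\mathcal L_Xg$. Let $\sM=\Box-d\dv=(\dv-d\tr)\Sy$ be the Maxwell operator. Let $P_0$ and $P_1$ be $\Box$ on functions and on one-forms, and let $P_2$ be the Lichnerowicz wave operator. They are intertwined by $\tr$ and $\dv$, and $2\dRic=-P_2+\Sy(\dv-\frac12d\tr)$. We define
\begin{align*}
 (L_1X)_I&=f_I{}^{KM}\nabla_KX_M, & (L_2\gamma)_{IJ}&=f_I{}^{KM}\nabla_K\gamma_{MJ}+f_J{}^{KM}\nabla_K\gamma_{MI},\\
 V_1X&=h^{KM}\nabla_KX_M+2\xi^KX_K, & (V_2\gamma)_J&=h^{KM}\nabla_K\gamma_{MJ}+3\xi^K\gamma_{KJ}.
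\end{align*}

\begin{lemma}\label{Identities}
We have
\begin{gather}
 L_1d=0,\quad \tr L_2=0,\quad L_2\Sy=\Sy L_1,\quad \dv L_2=L_1\dv,\quad \sM L_1=L_1\sM,\label{Ia}\\
 V_1d=2T,\quad V_2\Sy=dV_1+4T,\quad V_1L_1=\iota_\eta\sM,\quad \dv V_2=(V_1+2\iota_\xi)\dv-T\tr,\label{Ib}
\end{gather}
as well as
\begin{equation}\label{Ic}
\begin{split}
 \dRic\,L_2&=L_2\,\dRic,\\
 \sM V_2&=4T(\dv-d\tr)-2(V_2+2\iota_\xi)\dRic,\\
 V_2L_2&=L_1V_2+d\,\iota_\eta(\dv-d\tr)-2\iota_\eta\dRic .
\end{split}
\end{equation}
\end{lemma}
\pf Write $[\nabla_I,\nabla_J]X_K=C_{IJK}{}^MX_M$. Since the Ricci tensor vanishes,
$$
h^{KM}C_{KMIJ}=6\nabla_I\xi_J,\qquad f_{(I}{}^{MN}C_{J)KMN}=0,\qquad h^{IJ}\nabla_If_{JKM}=-2\xi^Jf_{JKM}.
$$
The first relation is the contracted Ricci identity for $h$. The second is the divergence of $\nabla_{(I}f_{J)KM}=0$. The third follows from the formula for $\nabla h$.

The difference $(L_2\Sy-\Sy L_1)X$ is a multiple of $f_{(I}{}^{MN}C_{J)KMN}X^K$, hence zero. The operators $L_s$ are formally symmetric, so transposition gives $\dv L_2=L_1\dv$. Composing with $\Sy$ gives $\sM L_1=L_1\sM$. Commuting derivatives, we find
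$$
(V_2\Sy X)_J=\nabla_JV_1X+4\xi^K\nabla_KX_J-2X^K\nabla_J\xi_K+h^{KM}C_{KMJN}X^N=(dV_1X+4TX)_J .
$$
In $V_1L_1X$, the terms containing $\nabla f$ and $\xi$ cancel, and the rest is $\iota_\eta\sM X$ by (\ref{fh}). The other identities in (\ref{Ia}) and (\ref{Ib}) follow by direct differentiation.

For (\ref{Ic}), note that modulo operators of order at most one,
$$
\Box L_2\equiv L_2\Box,\qquad \Box V_2\equiv(V_2+2\iota_\xi)\Box-2T\dv,\qquad V_2L_2\equiv L_1V_2+\iota_\eta\Box-\nabla_\eta\dv,
$$
while $\iota_\xi\Sy-T-d\iota_\xi$ has order zero. With (\ref{Ia}) and (\ref{Ib}), this shows that in each line of (\ref{Ic}) the difference of the two sides has order at most one. By (\ref{Ia}) and (\ref{Ib}) again, this difference annihilates every $\Sy X$. But the one-jet of $\Sy X$ at a point is arbitrary, so the difference is zero. \fin

We call \emph{reduced mode of spin} $s$ a mode such that $\Box\phi=0$ if $s=0$, $\sM X=V_1X=0$ if $s=1$, and $\dRic(\gamma)=V_2\gamma=0$ if $s=2$.

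\begin{coro}\label{Gauge}
Every mode solving the Maxwell or linearized Einstein equations is the sum of a reduced mode and a pure gauge mode. A reduced mode of the form $d\phi$ or $\Sy X$, with $T\phi=\sigma\phi$ or $TX=\sigma X$, vanishes. Reduced modes of spin $1$ and $2$ are divergence-free, and trace-free if $s=2$, so they are annihilated by $P_s$. They are mapped to reduced modes by $L_s$.
\end{coro}
\pf By (\ref{Ib}), $V_1d\phi=2\sigma\phi$, and the equation $V_2\Sy X=Y$ has the unique solution
$$
X=\frac1{4\sigma}\Big(Y-\frac1{6\sigma}dV_1Y\Big).
$$
This gives the first two assertions. If $\gamma$ is reduced, then $\dv\gamma=d\tr\gamma$ by (\ref{Ic}), and the last identity in (\ref{Ib}) becomes $3\sigma\tr\gamma=0$. Composing that identity with $\Sy$ gives $\Box V_1=(V_1+2\iota_\xi)\sM+2T\dv$, which settles the case $s=1$. The last assertion is read off from Lemma \ref{Identities}. \fin

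\subsection{Reduction to a radial equation}

Assume again that $ab(a^2-b^2)\neq0$. On the frame components of a mode, $\eta$ and $\xi'$ act as the numbers
$$
k=c\sigma+i(bm_1+am_2),\qquad j=(a^2+b^2)\sigma+i(am_1+bm_2).
$$
Thus $\K$ becomes the function $\sigma z^2+j+ck/z^2$, and $D$ becomes an ordinary differential operator in $z$. We set $\zeta=\frac Q2(A_++A_-)-\frac c{z^2}\eta=z^2\xi+\xi'$.

The map $X\mapsto X+\langle a\partial_\varphi+b\partial_\psi,X\rangle_{S^3}\,\partial_t$ identifies the complexified tangent bundle of $S^3$ with $\D_y$. Under this map, $\bg_y$ is the round metric, $\zeta$ and $\eta$ are the Killing fields $a\partial_\varphi+b\partial_\psi$ and $b\partial_\varphi+a\partial_\psi$, and
$$
D=\nabla^{S^3}+\sigma\zeta^\flat .
$$
In particular, the restriction of a mode to $\D_y$ is a smooth tensor on $S^3$ for each $r$. The local formulas of vector calculus for $D$ are rational identities in $(z,\sigma,j,k,c,q)$. They therefore hold for all values of these parameters, and in particular on $\D_x$.

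On one-forms ($s=1$) and trace-free symmetric tensors ($s=2$) over $\D_z$, we define
$$
J_vX=v\times X,\qquad (J_vR)_{il}=\epsilon_i{}^{mn}v_mR_{nl}+\epsilon_l{}^{mn}v_mR_{ni}.
$$
We let $\sL$ be the operator obtained by replacing $v$ with $D$, so that $\sL=\curl$ for $s=1$. We also put
$$
\sH=-D^2+s(s+1)-4\sigma J_\eta ,
$$
with $J=0$ for $s=0$. The next lemma is the reason for our choice of gauge.

\begin{lemma}\label{Decoupling}
If $V_1X=0$, then $(L_1X)|_{\D_z}=\sL(X|_{\D_z})$. If $V_2\gamma=0$ and $R_z$ is the $\bg$-trace-free part of $\gamma|_{\D_z}$, then
$$
(L_2\gamma)|_{\D_z}=\sL R_z-2\gamma(\xi,\eta)\,\bg .
$$
\end{lemma}
\pf Let $\Gamma=\gamma|_{\D_z}$. By (\ref{Gauss}),
$$
\nabla_m\gamma_{nl}=D_m\Gamma_{nl}+\bg_{mn}\gamma(\mathsf n,\cdot)_l+\bg_{ml}\gamma(\mathsf n,\cdot)_n+(\iota_\eta\epsilon)_{mn}\gamma(\xi,\cdot)_l+(\iota_\eta\epsilon)_{ml}\gamma(\xi,\cdot)_n .
$$
Contracting with $\epsilon_i{}^{mn}$ and using (\ref{fP}), we get
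$$
f_i{}^{KM}\nabla_K\gamma_{Ml}=\epsilon_i{}^{mn}D_m\Gamma_{nl}+\eta_i(V_2\gamma)_l-\gamma(\xi,\eta)\bg_{il}+\epsilon_{il}{}^n\gamma(\mathsf n,\cdot)_n .
$$
The last term and the contribution of the trace of $\Gamma$ are antisymmetric in $i,l$, and disappear on symmetrization. For $s=1$, the same computation gives $(L_1X)_i=(\curl X)_i+\eta_iV_1X$. \fin

We now introduce the radial equation. It contains a monic polynomial $F$ of degree $s$ and a constant $\Lambda$. For $s=0$, we take $F=1$, $\lambda=0$, and $\Lambda$ is free. Otherwise $F$ and $\Lambda$ are expressed through two numbers $\lambda,E$, which are subject to one relation:
\begin{align}
 s=1:&\quad F=z+\frac{E}{2\sigma},&&\Lambda=\lambda^2+E,&&\lambda E=2\sigma k,\label{C1}\\
 s=2:&\quad F=z^2+\frac{E}{2\sigma}z+\frac{\Pi}{8\sigma^2},&&\Lambda=\frac{\lambda^2}4+\frac{3E}2+3,&&\lambda\Pi=4\sigma(Ek-4\sigma c).\label{C2}
\end{align}
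Here $\Pi=E^2-\frac12(\lambda^2-4)E+8\sigma j+4\sigma\lambda k$. For $\lambda\ne0$, the relation in (\ref{C2}) can be written
\begin{equation}\label{Quadratic}
 E^2-\beta E+8\sigma\alpha=0,\qquad \alpha=j+\frac{\lambda k}2+\frac{2\sigma c}\lambda,\qquad \beta=\frac{\lambda^2-4}2+\frac{4\sigma k}\lambda .
\end{equation}
The radial equation is
\begin{equation}\label{Master}
 -\frac1z(zQ\Theta')'+\Big(\frac{\K^2}Q-\frac{k^2+2c\lambda}{z^2}+\Lambda\Big)\Theta+Q\sum_\pm\frac{F'(\pm z)A_\pm\Theta-F''\Theta}{F(\pm z)}=0 .
\end{equation}

For a trace-free symmetric tensor $R$, we write
$$
W=\dv R,\quad W_0=\eta\cdot W,\quad \Theta=\dv W,\quad \Xi=R\big(\eta,\zeta+\tfrac\lambda2\eta\big),\quad \sE R=-GW-2\sigma J_\eta R,
$$
where $GW$ is the trace-free symmetric part of $DW$. Let $\mathcal E_\lambda$ be the space of local solutions of $\sL R=\lambda R$. The following result is proved in Appendix \ref{Calculus}.

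\begin{prop}\label{ThreeD}
Let $\sigma c\ne0$.

1) For $s=1,2$ and $\lambda\neq0$, the space $\mathcal E_\lambda$ has dimension $2s$, and its elements are holomorphic wherever $zQ\ne0$.

2) Let $s=1$, $k\ne0$ and $0\neq X\in\mathcal E_\lambda$. Then $\lambda\neq0$. With $E,\Lambda$ given by (\ref{C1}), $\sH X=\Lambda X$ and $\Theta=\eta\cdot X$ is a non-zero solution of (\ref{Master}).

3) Let $s=2$. Then $\sE$ preserves $\mathcal E_\lambda$, and the map $I:R\mapsto(\Xi,W_0)$ is injective on $\mathcal E_\lambda$. If $\lambda\ne0$, then $I\sE=\sT I$, where $\sT=\left(\begin{smallmatrix}0&-\alpha\\8\sigma&\beta\end{smallmatrix}\right)$. If $\lambda=0$, then either $\mathcal E_0=0$, or $k\neq0$ and $\sE=4\sigma c/k$ on $\mathcal E_0$.

4) Let $s=2$, $0\ne R\in\mathcal E_\lambda$ and $\sE R=ER$. Then (\ref{C2}) holds, $\sH R=\Lambda R$, and $\Theta$ is a non-zero solution of (\ref{Master}).
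\end{prop}

For $z=x$, we call $\Theta\neq0$ a \emph{resonant solution} of (\ref{Master}) if
\begin{equation}\label{BC}
 (u-u_+)^{-\rho_+}\Theta\ \text{ is holomorphic at }u_+,\qquad \Theta\sim C\,e^{-\sigma z}z^{s-3/2}\ \text{ as }z\to+\infty,
\end{equation}
where $u=z^2$ and $\rho_+=\K(r_+)/Q'(r_+)$. We have $\rho_+=\sigma/(2\kappa)+i\rho_0$, where $\kappa>0$ is the surface gravity and $\rho_0$ is real and independent of $\sigma$.

\begin{prop}\label{Reduction}
Let $ab(a^2-b^2)\ne0$. Suppose that there is a non-zero reduced mode of spin $s$, with $\Re\sigma>0$ if $s\le1$. Then (\ref{Master}) has a resonant solution for some values of $\lambda,E,\Lambda$ satisfying
\begin{equation}\label{Angular}
 \Lambda=\Lambda_0-\sigma^2a_0^2+i\sigma\vartheta,\qquad |\lambda|\le C(\Lambda_0^{1/2}+|\sigma|),\qquad |\Im\lambda|\le C\Re\sigma .
\end{equation}
Here $\Lambda_0,a_0,\vartheta$ are real, $\Lambda_0\ge s(s+1)$, $a_0^2\le a^2+b^2$, $|\vartheta|\le C$, and $C$ depends only on $\mu,m_1,m_2$.
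\end{prop}
\pf The reduced modes with given $\sigma,m_1,m_2$ form a finite-dimensional space, by Corollary \ref{Gauge} and Proposition \ref{Fredholm} below. For $s=0$, we have $\Sigma\Box=D_y^2-D_x^2$, and we choose in this space an eigenvector of $D_y^2$. For $s=1,2$, we choose an eigenvector of $L_s$, with eigenvalue $\lambda$. By Lemma \ref{Decoupling}, its two projections solve $\sL R=\lambda R$.

If $s=1$, then $k\ne0$. The $A_\pm$ components of $L_1X=\lambda X$ read $A_\pm X(\eta)=(k\pm\lambda z)X(A_\pm)$. Hence $X(\eta)\not\equiv0$, both projections are non-zero, and Proposition \ref{ThreeD} applies to each.

Let $s=2$. We claim that $I(R_x)=I(R_y)$. By (\ref{Inverse}) and $\tr\gamma=0$, the traces of $\gamma|_{\D_x}$ and $\gamma|_{\D_y}$ are the same function $\Phi$. By Lemma \ref{Decoupling}, $\lambda\Phi=-6\gamma(\xi,\eta)$. Since $\zeta_x-\zeta_y=\Sigma\xi$, we obtain
$$
\Xi(R_x)-\Xi(R_y)=\Sigma\big(\gamma(\xi,\eta)+\lambda\Phi/6\big)=0 .
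$$
Moreover $W_0(R_z)=\dv_z(\iota_\eta\gamma)-k\Phi/3$, and $(\dv_y-\dv_x)\iota_\eta\gamma=\Sigma\dv\iota_\eta\gamma=0$. This proves the claim.

The common value $I$ is not identically zero. Otherwise $R_x=R_y=0$ by injectivity, and $\gamma(\eta,\eta)=-x^2\Phi/3=-y^2\Phi/3$ gives $\Phi=0$. Only the four components pairing a vector $A_\pm$ of $\D_x$ with one of $\D_y$ could then be non-zero. By (\ref{Conn}), the eigenvalue equation for the component $\gamma_{++}$ of this type reduces to
$$
\Big(\lambda+\frac kx+\frac ky+\frac{2c}{xy}\Big)\gamma_{++}=0,
$$
and similarly for the others. As $c\neq0$, we would get $\gamma=0$.

Let $\mathcal R$ be the space of radial solutions of $\sL R=\lambda R$ which behave like a mode at the horizon and at infinity. Let $\mathcal A$ be the space of smooth solutions on $S^3$ with azimuthal numbers $m_1,m_2$. The frame $A_-,QA_+,\eta$ and the connection (\ref{Conn}) extend smoothly to the future horizon, so both spaces are invariant under $\sE$. If $\lambda\neq0$, the characteristic polynomials $\chi_1,\chi_2$ of $\sE$ on $\mathcal R$ and $\mathcal A$ satisfy $\chi_1(\sT)I=\chi_2(\sT)I=0$. They therefore have a common root $E$. If $\lambda=0$, both spaces are non-zero and $\sE$ is the same scalar $E$ on them.

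For every $s$, we have thus found a radial solution $\Theta\neq0$ of (\ref{Master}) and a smooth eigenvector $R$ of $\sH$ on $S^3$, with the same $\lambda$ and $\Lambda$. The function $\Theta$ is $\exp(\int\K/Q\,dz)$ times a function smooth up to $r_+$, which is a regular singular point. It is also temperate or outgoing at infinity. This gives (\ref{BC}). Finally, normalize $R$ in $L^2(S^3)$. The operators $\nabla_\zeta$, $J_\eta$ and $J_\zeta$ are antisymmetric, and they are bounded when $m_1,m_2$ are fixed. Hence (\ref{Angular}) follows from $\Lambda=\langle\sH R,R\rangle$ and $\lambda=\langle\sL R,R\rangle$, with $\Lambda_0=\|\nabla R\|^2+s(s+1)$ and $a_0^2=\|\,|\zeta|R\|^2$. \fin

\section{Spectral properties of the radial equation}\label{Radial}

\subsection{Analytic continuation}

Let $N(u)=(-1)^sF(z)F(-z)$ and $\Delta=uQ=(u-u_+)(u-u_-)$. In the variable $u$, equation (\ref{Master}) becomes
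\begin{equation}\label{MasterU}
 4N\Big(\frac{\Delta}{N}\Theta_u\Big)_u=\Big[\frac{\K^2}Q-\frac{k^2+2c\lambda}u+\Lambda+\sum_\pm\frac{\K F'(\pm z)-QF''}{F(\pm z)}\Big]\Theta ,
\end{equation}
and its coefficients are rational in $u$. We regard $\sigma,j,k,c,q,\lambda,E$ (or $\Lambda$ if $s=0$) as independent \emph{data}, subject to $\sigma\ne0$, $u_+\ne u_-$ and the relation in (\ref{C1}) or (\ref{C2}). We say that the data are \emph{real} if $\sigma,j,k$ are imaginary, the other numbers are real, and $q<-2|c|$. In that case $F(-z)=(-1)^s\overline{F(z)}$ for real $z$, the coefficients of (\ref{MasterU}) are real, and $N\ge0$ on $[0,\infty)$.

When $N(u_-)\ne0$, the exponents at $u_-$ are $\pm\rho_-$, where
$$
\rho_-=\frac{\sigma u_-^{3/2}+ju_-^{1/2}+kcu_-^{-1/2}}{2(u_+-u_-)} .
$$
Since $c^2=u_+u_-$, the pair $\pm\rho_-$ is continuous also at $c=0$. It is imaginary for real data. The relation between the data can be solved for $k$ if $s=1$, and for $c$ if $s=2$. Hence all data are limits of \emph{generic} ones, and real data are limits of generic real ones. By generic we mean that $ckN(0)N(u_+)N(u_-)\ne0$, that $2\rho_-\notin\mathbb Z$, that $\lambda\ne0$ if $s\ge1$, and that (\ref{Quadratic}) has distinct roots if $s=2$.

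\begin{lemma}\label{Continuation}
Every solution of (\ref{MasterU}) continues holomorphically along all paths avoiding $u_\pm$. If $\rho_-$ is imaginary, it is $O(|\log|u-u_-||)$ in sectors at $u_-$. The same is true for any limit of such equations in which the coefficients converge off a finite set and $u_+\neq u_-$.
\end{lemma}
\pf Take generic data. For $s=2$, the space $\mathcal E_\lambda$ is the sum of two eigenspaces of $\sE$. Each is mapped injectively by $\Theta$ into the solutions of the corresponding equation (\ref{Master}), so each has dimension two. Thus, for $s=1,2$, all solutions of (\ref{Master}) come from $\mathcal E_\lambda$, and are holomorphic at the zeros of $N$. At $u=0$, the poles of $\K^2/Q$ and $k^2/u$ cancel. By (\ref{C1}) or (\ref{C2}), the sum in (\ref{MasterU}) has polar part $2c\lambda/u$. So $u=0$ is a regular point. Finally, with $w=u-u_-$, each solution has in a fixed disc the form
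$$
\Theta=w^{-\rho_-}\chi_1+\frac{w^{\rho_-}-w^{-\rho_-}}{\sin2\pi\rho_-}\,\chi_2 ,
$$
with $\chi_1,\chi_2$ holomorphic. Here $2iw^{\rho_-}\chi_2$ is the continuation of $\Theta$ around $u_-$ minus $e^{-2\pi i\rho_-}\Theta$.

When the equations converge, solutions with fixed Cauchy data converge along circles avoiding the singular points, and so do $\chi_1,\chi_2$. Cauchy's formula then carries both assertions to the limit. \fin

In particular, the function in the first condition of (\ref{BC}) is holomorphic for $|u-u_+|<|u_+-u_-|$, so this condition passes to limits. We also recall that the solution asymptotic to $e^{-\sigma z}z^{s-3/2}$ keeps this behaviour for $|\arg\sigma z|\le\pi$, and depends continuously on the data \cite[Chapter 7]{Ol}.

\subsection{Real frequencies}

\begin{prop}\label{RealAxis}
For real data, there is no resonant solution.
\end{prop}
\pf By complex conjugation, we may assume $\sigma=-i\omega$ with $\omega>0$. Let $\Theta\sim e^{i\omega z}z^{s-3/2}$, and continue it through the upper half of the $u$-plane. The flux
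$$
\mathcal F=\frac\Delta N\Im\big(\overline\Theta\,\Theta_u\big)
$$
is constant on each of $(-\infty,u_-)$, $(u_-,u_+)$ and $(u_+,\infty)$. Indeed, it is a multiple of the normalized Wronskian of two solutions which are holomorphic there. Call its values $\mathcal F_1,\mathcal F_2,\mathcal F_3$. The asymptotics at $+\infty$ give $\mathcal F_3>0$. As $u\to-\infty$ we have $z=i|z|$, so $\Theta$ decays exponentially and $\mathcal F_1=0$.

We claim that $\mathcal F_2\le0$. By continuity, it is enough to consider generic real data. Then $\rho_-=i\varrho$ with $\varrho\neq0$ real, and $N(u_-)>0$. Near $u_-$,
$$
\Theta=C_1w^{i\varrho}(1+O(w))+C_2w^{-i\varrho}(1+O(w)),\qquad w=u-u_- ,
$$
where the two terms are the Frobenius solutions. With $C_0=(u_+-u_-)/N(u_-)>0$, we get
$$
\mathcal F_2=-C_0\varrho\big(|C_1|^2-|C_2|^2\big),\qquad \mathcal F_1=-C_0\varrho\big(e^{-2\pi\varrho}|C_1|^2-e^{2\pi\varrho}|C_2|^2\big).
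$$
Since $\mathcal F_1=0$, it follows that $\mathcal F_2=-C_0\varrho(e^{4\pi\varrho}-1)|C_2|^2\le0$, whatever the sign of $\varrho$.

If $\Theta$ were resonant, it would be $(u-u_+)^{\rho_+}$ times a holomorphic function, with $\rho_+$ imaginary. Passing above $u_+$ would give $\mathcal F_2=|e^{i\pi\rho_+}|^2\mathcal F_3>0$, a contradiction. \fin

In the rest of this section, $s,\mu,m_1,m_2$ are fixed. We consider a sequence of data furnished by Proposition \ref{Reduction}, with $\Re\sigma>0$ and with $(a,b)$ tending to a non-extreme limit, which may be $(0,0)$. We omit the index of the sequence and pass freely to subsequences.

\subsection{Low frequencies}

\begin{prop}\label{Low}
If $\Lambda_0$ is bounded, then $\sigma$ does not tend to $0$.
\end{prop}
\pf Suppose $\sigma\to0$. By (\ref{Angular}), $\lambda,E,\Lambda$ have real limits, and the limit of $\Lambda$ is at least $s(s+1)$.

We first check that each root $z_i$ of $F$ either stays bounded or is such that $\sigma z_i$ has a non-zero limit. For $s=1$, either $\lim E\ne0$, or $\lim\lambda^2\ge2$ and $E/\sigma=2k/\lambda$ is bounded. For $s=2$, both roots are of the second kind if $\lim\Pi\ne0$. Otherwise, $E=0$ or $2E=\lambda^2-4$ in the limit, and $\lim\lambda^2\ge6$ in either case. Then (\ref{C2}) gives
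\begin{equation}\label{Fform}
 F=z^2+\frac E{2\sigma}\Big(z+\frac k\lambda\Big)-\frac{2c}\lambda .
\end{equation}
If $\lim E\ne0$, there is one root of each kind. If $\lim E=0$, then $E/\sigma=8\alpha/(\beta-E)$ is bounded, and so are both roots.

Let $d\le s$ be the number of bounded roots. For $Z\le z\le\varepsilon/|\sigma|$, with $Z$ large and $\varepsilon$ small, (\ref{Master}) reads
\begin{equation}\label{Euler}
 z^2\Theta''+(3-2d)z\Theta'-\big(\Lambda-2d(d-1)\big)\Theta=O(z^{-1}+|\sigma|z)\,(|\Theta|+|z\Theta'|).
\end{equation}
The limiting exponents of the left side are $p_\pm=d-1\pm\nu$, where $\nu^2=\lim\Lambda+1-d^2\ge d+1$. In particular $p_-<0$.

In the variable $w=\sigma z$, the equations converge to (\ref{Master}) with $Q=\K=w^2$, $k=c=0$, and a real polynomial $F$ vanishing to order $d$ at $0$. The exponents of this equation at $w=0$ are $p_\pm$. After normalization, $\Theta$ converges to its solution $\Theta_\infty\sim e^{-w}w^{s-3/2}$. On the imaginary axis the equation is real, and the flux of $\Theta_\infty$ is a non-zero constant. The flux of a solution $O(w^{p_+})$ would be $O(|w|^{2\nu})$, hence zero. Therefore $w\Theta_\infty'/\Theta_\infty\to p_-$ as $w\to0$.

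It follows that $Y=z\Theta'/\Theta$ is close to $p_-$ at $z=\varepsilon/|\sigma|$. By (\ref{Euler}),
$$
zY'=-(Y-p_+)(Y-p_-)+O(Z^{-1}+\varepsilon)(1+|Y|),
$$
up to a term tending to zero along the sequence. A small disc around $p_-$ is thus invariant as $z$ decreases down to $Z$.

We now normalize $\Theta$ at $z=Z$ and pass to the limit at fixed $z$. We obtain a solution $\Theta_0\ne0$ of the limiting equation, for which infinity is a regular singular point with exponents $p_\pm$. Since $Y$ stays near $p_-$, the function $u^{-p_-/2}\Theta_0$ is holomorphic at $u=\infty$. The first condition of (\ref{BC}) persists, and $\rho_\pm$ are now imaginary. By Lemma \ref{Continuation},
$$
\chi=(u-u_+)^{-\rho_+}(u-u_-)^{\rho_+-p_-/2}\,\Theta_0
$$
is single-valued and holomorphic on the Riemann sphere minus $u_-$. It tends to $0$ at $u_-$, because $p_-<0$. By Liouville's theorem $\chi=0$, a contradiction. \fin

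\subsection{High frequencies}

\begin{prop}\label{High}
The sequence $H^2=\Lambda_0+|\sigma|^2$ is bounded.
\end{prop}
\pf Suppose $H\to\infty$. By complex conjugation, we may assume $\Im\sigma\le0$.

\medskip\noindent\emph{Step 1: normal form.} By (\ref{Angular}), the leading part of the bracket in (\ref{MasterU}) is $\Lambda_0+\sigma^2/v$, where
$$
\frac1v=u+\mu+a^2+b^2-a_0^2+\frac{\mu^2u}{\Delta}.
$$
This function is positive on $(u_+,\infty)$, has positive second derivative, and tends to infinity at both ends. Define $\tau\in\R$ by $d\tau=du/(2\sqrt{v\Delta})$, with $\tau=0$ at the maximum of $v$. Then $v_\tau$ has the sign of $-\tau$, and $v_{\tau\tau}(0)<0$. The functions $u$ and $v$ extend holomorphically to three regions:
\begin{itemize}
\item a neighbourhood of $\R$;
\item a half-plane $\Re\tau\le-\tau_1$, with $\tau_1>1$, where they are holomorphic in $e^{2\kappa\tau}$ and $v\sim Ce^{2\kappa\tau}$;
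\item a sector around the positive axis, where $z\sim\tau$ and $v\sim\tau^{-2}$.
\end{itemize}
Put $\ell=\max(1,\Re\tau)$. Equation (\ref{MasterU}) becomes
\begin{equation}\label{Normal}
 \Theta_{\tau\tau}+P\Theta_\tau=(U+B)\Theta,\qquad U=\sigma^2+\Lambda_0v .
\end{equation}
At distance $\gtrsim\ell$ from the zeros of $N$, we have
\begin{equation}\label{Errors}
 |P|\lesssim\ell^{-1},\qquad |B|\lesssim|\sigma|\ell^{-1}+\ell^{-2}+H|v|,\qquad |U_\tau|\lesssim\Lambda_0|v|\ell^{-1}.
\end{equation}
We call the sequence \emph{trapped} if $U(0)=o(H^2)$. In that case $\sigma/|\sigma|\to-i$ and $\Lambda_0v(0)/|\sigma|^2\to1$. Otherwise, we may assume $|U(0)|\gtrsim H^2$.

\medskip\noindent\emph{Step 2: the zeros of $F$.} Suppose that the sequence is trapped, or that $\sigma$ is bounded. Then $\Lambda/H^2$ has a positive limit. The limits $\hat\lambda,\hat E$ of $\lambda/H$ and $E/H^2$ are real, and the limit $\hat k$ of $k/H$ is imaginary. For $s=2$, dividing the relation (\ref{C2}) by $H^5$ gives $\hat\lambda\hat E(2\hat E-\hat\lambda^2)=0$. Up to a constant factor, $F$ is given in the three cases by
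\begin{equation}\label{Shapes}
\begin{array}{lll}
 \hat\lambda=0: & 1+(4\sigma Ez+8\sigma^2z^2)/\Pi & \longrightarrow\ 1,\\[2pt]
 2\hat E=\hat\lambda^2\neq0: & z+k/\lambda+(2\sigma/E)(z^2-2c/\lambda) & \longrightarrow\ z+\hat k/\hat\lambda,\\[2pt]
 \hat E=0: & \text{(\ref{Fform}) with }E/\sigma=8\alpha/(\beta-E) & \longrightarrow\ (z+2\hat k/\hat\lambda)^2 .
\end{array}
\end{equation}
For $s=1$, we use $1+2\sigma z/E$ if $\hat\lambda=0$, and $z+k/\lambda$ otherwise. In every case the limit has only imaginary roots. So, under either assumption, $N$ has no zero near any compact part of $[u_+,\infty)$.

\medskip\noindent\emph{Step 3: a path.} Fix a small $\varepsilon>0$. Let $\tau_0\le-\tau_1$ be the largest number such that $\Lambda_0v(\tau_0)\le\varepsilon^2|\sigma|^2$. Let $\Gamma$ be the broken line through $0$, oriented from left to right, which is horizontal for $\tau_0\le\Re\tau\le-\tau_1$ and has slope $\varepsilon$ elsewhere. On the part $\Re\tau\ge\tau_0$,
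$$
-C\varepsilon\le\arg v\le-C^{-1}\varepsilon\min(1,|\tau|^2).
$$
As $\Im\sigma^2\le0$, the function $U$ lies there in the closed lower half-plane. It does not suffer cancellation, except near $0$ in the trapped case. On the horizontal part, $\Lambda_0|v|\gtrsim\varepsilon^2|\sigma|^2$, so $\Im U\le-C_\varepsilon^{-1}|U|$. On the part $\Re\tau\le\tau_0$, we have $U=\sigma^2(1+O(\varepsilon^2))$. On the sloping parts, the factor $d\tau^2$ turns $U$ away from the negative axis by an angle close to $2\varepsilon$. Consequently, for a continuous branch of $\sqrt U$ tending to $\sigma$ at both ends,
\begin{equation}\label{Progressive}
 |U|\gtrsim|\sigma|^2+\Lambda_0|v|,\qquad \Re(\sqrt U\,d\tau)\gtrsim|\sqrt U\,d\tau|\qquad\text{on }\Gamma,
\end{equation}
with constants depending on $\varepsilon$.

In the trapped case, we remove the part $|\Re\tau|<1$ and add the upward segments from $-1-i\varepsilon$ to $-1$ and from $1$ to $1+i\varepsilon$. There $\sqrt U$ is close to $-i|U|^{1/2}$, so (\ref{Progressive}) holds on the two resulting paths.

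The polynomial $N$ has at most two zeros, and $\Gamma$ comes near them a bounded number of times. A $C^1$-small deformation on intervals of length comparable to $\ell$ keeps $\Gamma$ at distance $\gtrsim\ell$ from them and preserves (\ref{Progressive}). By Lemma \ref{Continuation}, the value of $\Theta$ does not depend on the side on which we pass.

\medskip\noindent\emph{Step 4: a Riccati equation.} Let $\mathcal G=(\Theta_\tau-\sqrt U\Theta)/(\Theta_\tau+\sqrt U\Theta)$. By (\ref{Normal}), (\ref{Errors}) and (\ref{Progressive}),
$$
\mathcal G_\tau=-2\sqrt U\,\mathcal G+O(\delta)|\sqrt U|(1+|\mathcal G|)^2,\qquad \delta=\ell^{-1}|U|^{-1/2}+\ell^{-2}|U|^{-1}+H^{-1}.
$$
Wherever $\delta$ is small, the inequality $|\mathcal G|\le\frac12$ propagates forward along $\Gamma$, and $|\mathcal G|\ge2$ propagates backward. By (\ref{BC}), $\Theta_\tau/\Theta\to-\sigma$ at the right end, so $|\mathcal G|\ge2$ there.

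Suppose first that $\sigma$ is bounded. Then $\delta$ is small on the part of $\Gamma$ to the right of the point $\tau_X$ of the horizontal segment where $\Lambda_0|v|=X$, provided the constant $X$ is large. By Step 2, in the variable $\Lambda_0(u-u_+)$ the equation converges to the modified Bessel equation. Since $\Re\rho_+\ge0$, the normalized solution $\Theta$ converges to a multiple of $I_{2\rho_+}(\kappa^{-1}\sqrt{\Lambda_0v})$. As $I_\nu'/I_\nu\to1$ at infinity, $|\mathcal G(\tau_X)|\le\frac12$ for large $X$. This inequality propagates to the right end, a contradiction.

Suppose next that $|\sigma|\to\infty$. Then $\delta\to0$ uniformly on $\Gamma$. At the left end, $\Theta_\tau/\Theta\to2\kappa(\rho_++n)$ for an integer $n\ge0$. By (\ref{Errors}) and the indicial equation, this limit is $\pm\sigma+O(1)$. The minus sign is impossible, since $\Re\sigma\ge0$ gives $|2\sigma+2\kappa n|\ge2|\sigma|$. So $|\mathcal G|\le\frac12$ at the left end. If the sequence is not trapped, this is again a contradiction.

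\medskip\noindent\emph{Step 5: the trapped case.} Here Step 4 gives $|\mathcal G(-1)|\le\frac12$ and $|\mathcal G(1)|\ge2$. On the real interval $[-1,1]$, set $\Psi=\Theta\exp(\frac12\int P)$, so that $\Psi_{\tau\tau}=(U+\tilde B)\Psi$. Since $\sqrt U$ is close to $-i|U|^{1/2}$ at $\pm1$, and is large, we get
\begin{equation}\label{Outflow}
 \Im(\overline\Psi\Psi_\tau)(-1)<0<\Im(\overline\Psi\Psi_\tau)(1).
\end{equation}
Use for $F$ the expressions of Step 2, and keep $\Lambda_0,a_0,\vartheta$ fixed. Then $\tilde B/\sigma$ is a bounded holomorphic function of $(1/\sigma,\lambda/\sigma,E/\sigma^2)$ near the limit point. Moreover, $\tilde B$ is real when $\sigma$ is imaginary and $\lambda,E$ are real. By (\ref{Angular}), $\Im\lambda=O(\Re\sigma)$ and $\Im E=O(|\sigma|\Re\sigma)$. Replacing $(\sigma,\lambda,E)$ by $(i\Im\sigma,\Re\lambda,\Re E)$ thus moves the three arguments by $O(\Re\sigma/|\sigma|)$. Hence $\Im\tilde B=O(\Re\sigma)$, and
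$$
\Big[\Im(\overline\Psi\Psi_\tau)\Big]_{-1}^1=\Re\sigma\int_{-1}^1\big(2\Im\sigma+O(1)\big)|\Psi|^2\,d\tau\le0,
$$
because $\Im\sigma\to-\infty$. This contradicts (\ref{Outflow}). \fin

\begin{coro}\label{Compact}
Along the sequence, $\sigma$ stays in a compact subset of $\{\Re\sigma>0\}$.
\end{coro}
\pf By Proposition \ref{High} and (\ref{Angular}), the data converge along a subsequence. By Proposition \ref{Low}, the limit of $\sigma$ is not $0$. If it were imaginary, the limiting data would be real by (\ref{Angular}). The solutions normalized at infinity would then converge to a resonant solution, contrary to Proposition \ref{RealAxis}. \fin

\section{Fredholm theory and deformation of the black hole}\label{Deformation}

\subsection{Fredholm theory}

The following statement does not depend on the previous sections. It is a standard consequence of the estimates of Vasy \cite{Va} and Melrose \cite{Me}. These are combined for tensor wave operators on the Kerr metric in \cite[Section 4]{HHV}, and for scalar waves on the present metric in \cite{Pe}.

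\begin{prop}\label{Fredholm}
Fix $s,\mu,m_1,m_2$, and let $(a,b)$ range over the non-extreme values.

1) For $\Re\sigma\ge0$, $\sigma\ne0$, the modes annihilated by $P_s$ form a finite-dimensional space.

2) The set of $(a,b,\sigma)$ for which this space is non-zero is closed in the region $\Re\sigma>0$. The projection to the $(a,b)$-plane of its part in this region is open.
\end{prop}
\pf We check the hypotheses of the quoted estimates. Extend the metric to $r\ge r_+-\delta$. Choose a time function $t_*$ with $\xi t_*=1$, with timelike differential, and equal to $t$ for large $r$. Let $\hat P(\sigma)$ be the operator induced by $P_s$ on fields with time dependence $e^{\sigma t_*}$.

By (\ref{Inverse}), in ingoing coordinates the radial part of $\Sigma g^{-1}$ is $Q\partial_r^2+2\K\partial_r+r^{-2}\eta^2$. Since $m_1,m_2$ are fixed, we may replace $\K$ and $\eta$ by their values. Then $\Sigma\hat P(\sigma)$ has the scalar principal part $Q\partial_r^2+\Delta_{S^3}$. This is elliptic for $r>r_+$ and hyperbolic for $r<r_+$, and $Q$ has a simple zero at $r_+$. The radial point estimates of \cite[Section 2]{Va} apply at $r_+$ in $H^n$ for large $n$, the matrix terms of lower order affecting only the threshold for $n$ (see also \cite{Zw}). They, together with the uniqueness and solvability of the hyperbolic problem in $r<r_+$, identify the modes with solutions on the extended region.

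For large $r$, $\hat P(\sigma)$ is a short-range perturbation of $\Delta_{\R^4}-\sigma^2$. If $\sigma$ is imaginary, the transport equation at infinity lowers the order of an outgoing symbol to $-3/2$, and the estimates of \cite{Me} give 1). If $\Re\sigma>0$, the operator is elliptic at infinity, so temperate solutions decay rapidly. We then have
$$
\|\gamma\|_{H^n}\le C\big(\|\hat P(\sigma)\gamma\|_{H^{n-1}}+\|\gamma\|_{L^2(r\le C)}\big)
$$
and the dual estimate, locally uniformly in $(a,b,\sigma)$. This gives 1), and the closedness in 2) by compactness. It also shows that $\hat P(\sigma)$ is a holomorphic Fredholm family, which is invertible for large $\Re\sigma$ by the energy estimate. Its inverse is therefore meromorphic, and its poles persist under perturbation of the coefficients \cite[Section 2.7]{Va}. This gives the openness. \fin

\subsection{Mode stability}

We shall use the theorem of Ishibashi and Kodama \cite{IK}, completed by \cite{KI} for the harmonics of degree $0$ and $1$. It states that for $a=b=0$, every growing mode solving $\dRic(\gamma)=0$ has the form $\Sy X$ in $\{r>r_+\}$, with $TX=\sigma X$. We can now prove

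\begin{thm}\label{Wave}
For $|a|+|b|<\sqrt\mu$, the operators $P_0,P_1,P_2$ annihilate no non-zero growing mode.
\end{thm}
\pf We fix $\mu,m_1,m_2$ and argue by induction on $s$. Assume the result for spins less than $s$.

A non-zero growing mode in the kernel of $P_s$ produces a non-zero reduced mode with the same $\sigma$. This is clear for $s=0$. For $s=1,2$, its divergence and trace vanish by the induction hypothesis, so it solves the Maxwell or linearized Einstein equations. If its reduced part were zero, it would be $d\phi$ or $\Sy X$ with $P_0\phi=0$ or $P_1X=0$, hence zero.

For $a=b=0$, there is no non-zero growing reduced mode. For $s=0,1$, the conserved energy on $\{t=\text{const}\}$ is finite and non-negative, so $\phi=0$ or $dX=0$. In the latter case $X=d(\sigma^{-1}\iota_\xi X)$, and Corollary \ref{Gauge} gives $X=0$. For $s=2$, we use the theorem just quoted and Corollary \ref{Gauge}.

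Let $\mathcal U$ be the set of $(a,b)$ for which $P_s$ annihilates a non-zero growing mode. It is open by Proposition \ref{Fredholm}, and does not contain $(0,0)$. Suppose that it is not empty. It then contains a point with $ab(a^2-b^2)\neq0$. Let $\varepsilon_0\ge0$ be the smallest number such that $\varepsilon(a,b)\in\mathcal U$ for all $\varepsilon\in(\varepsilon_0,1]$. Then $\varepsilon_0(a,b)\notin\mathcal U$. Choose $\varepsilon_n\downarrow\varepsilon_0$ and corresponding exponents $\sigma_n$. By Proposition \ref{Reduction} and Corollary \ref{Compact}, a subsequence of $\sigma_n$ converges in $\{\Re\sigma>0\}$. By Proposition \ref{Fredholm}, $\varepsilon_0(a,b)\in\mathcal U$, a contradiction. \fin

\noindent\textbf{Proof of Theorem \ref{Main}}. By Corollary \ref{Gauge}, it suffices to show that reduced modes vanish. They are annihilated by $P_s$, so part 1) follows from Theorem \ref{Wave}. For part 2), a non-zero reduced mode of spin $2$ with imaginary $\sigma$ would give a resonant solution by Proposition \ref{Reduction}. Its data would be real by (\ref{Angular}), which Proposition \ref{RealAxis} forbids. \fin

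\appendix
\section{Vector calculus and derivation of the radial equation}\label{Calculus}

In this Appendix, we prove Proposition \ref{ThreeD}. We write $X_\pm=X(A_\pm)$, $\zeta_\lambda=\zeta+\frac\lambda2\eta$, and $\eta\odot X$ for the trace-free part of $\eta_{(i}X_{l)}$. From (\ref{Conn}),
$$
D_i\eta_l=-\epsilon_{ilm}\zeta^m,\qquad D_i\zeta_l=-\epsilon_{ilm}\eta^m,\qquad \eta\cdot\eta=-z^2,\qquad \eta\cdot\zeta=c .
$$
The commutator $[D_i,D_l]$ is the curvature of the unit sphere plus the scalar $-2\sigma\epsilon_{ilm}\eta^m$. For a one-form $X$, it follows that
\begin{gather}
 \dv\curl X=-2\sigma\,\eta\cdot X,\qquad \curl^2X=D\dv X-D^2X+2X-2\sigma\,\eta\times X,\label{A1}\\
 D(\eta\cdot X)=kX+\eta\times\curl X,\qquad D(\zeta\cdot X)=(\sigma z^2+j)X+\zeta\times\curl X,\label{A2}
\end{gather}
and $D_\eta X=kX+X\times\zeta$. In components,
\begin{equation}\label{A3}
\begin{gathered}
 (\eta\times X)_+=zX_+,\qquad z(\zeta\times X)_+=\eta\cdot X-cX_+,\qquad \zeta\cdot X=\tfrac Q2(X_++X_-)-\tfrac c{z^2}\,\eta\cdot X,\\
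 D^2\Theta=-\tfrac1z(zQ\Theta')'+\big(\K^2/Q-k^2/z^2\big)\Theta .
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Proof of 1)}. Let $\nu$ be the unit normal to the level sets of $z$. The coefficient of the normal derivative in $\sL$ is $J_\nu$. Its kernel is spanned by $e=\nu$ if $s=1$, and by $e=\nu\otimes\nu-\bg/3$ if $s=2$. It is invertible on the orthogonal complement of $e$, which has dimension $2s$. Since $\nu\cdot\curl\nu=0$, the $e$-component of $\sL(\phi e)$ vanishes for any function $\phi$. Hence, for $\lambda\ne0$, the $e$-component of $\sL R=\lambda R$ expresses the $e$-component of $R$ algebraically in terms of the others. These satisfy a first order linear system which is regular wherever $zQ\neq0$. \fin

\noindent\textbf{Proof of 2)}. Let $\Theta=\eta\cdot X$. By (\ref{A1}) and (\ref{A2}),
$$
\lambda\dv X=-2\sigma\Theta,\qquad D\Theta=kX+\lambda\,\eta\times X .
$$
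So $A_\pm\Theta=(k\pm\lambda z)X_\pm$. Since $k\neq0$, we get $\Theta\ne0$, and then $\lambda\ne0$. The second identity of (\ref{A1}) gives $\sH X=\Lambda X$. Taking the divergence of $D\Theta$, with $\dv(\eta\times X)=-2\zeta\cdot X-\lambda\Theta$, we obtain $-D^2\Theta-2\lambda\,\zeta\cdot X=\Lambda\Theta$. By (\ref{A3}), this is (\ref{Master}). \fin

\noindent\textbf{Proof of 3) and 4)}. Let $Y=R(\eta,\cdot)$. For any trace-free symmetric $R$,
\begin{equation}\label{A4}
 \epsilon_i{}^{mn}D_mR_{nl}=\tfrac12(\sL R)_{il}+\tfrac12\epsilon_{ilm}W^m .
\end{equation}
Taking the divergence and the curl of (\ref{A4}), we find
\begin{equation}\label{A5}
 \dv\sL R=\curl W-4\sigma Y,\qquad \sL^2R=-4D^2R+6GW+12R-4\sigma J_\eta R .
\end{equation}
The second identity means that $\sH=\frac14\sL^2+\frac32\sE+3$. The transpose of the first, in which $\sigma$ changes sign, is $\sL GX=G\curl X-4\sigma\,\eta\odot X$. Moreover, $[J_v,J_w]=J_{v\times w}$ and the formula for $D\eta$ give $[\sL,J_\eta]R=2\,\eta\odot W-2GY$. Combining these three relations, we get $[\sL,\sE]=0$.

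From now on, let $R\in\mathcal E_\lambda$. By (\ref{A1}), (\ref{A4}) and (\ref{A5}),
\begin{equation}\label{A6}
 \curl W=\lambda W+4\sigma Y,\qquad \lambda\Theta=-6\sigma W_0,\qquad \curl Y=R\zeta_\lambda+\tfrac12\,\eta\times W .
\end{equation}
With (\ref{A1}) and (\ref{A4}), this yields
\begin{align*}
 \dv GW&=\tfrac23D\Theta+\big(2-\tfrac{\lambda^2}2\big)W-3\sigma\,\eta\times W-3\sigma\lambda Y-2\sigma R\zeta,\\
 \dv J_\eta R&=\tfrac32\,\eta\times W-3R\zeta-\tfrac\lambda2Y .
\end{align*}
Using also (\ref{A2}), we arrive at
\begin{align}
 \dv\sE R&=-\tfrac23D\Theta+\tfrac12(\lambda^2-4)W+8\sigma R\zeta_\lambda,\label{A7}\\
 (\sE R)\eta&=-kW-W\times\zeta-\tfrac\lambda2\,\eta\times W-4\sigma\,\eta\times Y+\tfrac13\Theta\,\eta .\label{A8}
\end{align}
Contract (\ref{A7}) with $\eta$ and (\ref{A8}) with $\zeta_\lambda$. By (\ref{A2}), $(\zeta\times\eta)\cdot\curl W=(\sigma z^2+j)W_0-k\,\zeta\cdot W$, and we obtain
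\begin{equation}\label{A9}
 \Xi(\sE R)=-\big(j+\tfrac{\lambda k}2\big)W_0+\tfrac c3\Theta,\qquad W_0(\sE R)=\tfrac12(\lambda^2-4)W_0-\tfrac{2k}3\Theta+8\sigma\Xi .
\end{equation}
Finally, put $Z=zY_+$ and $\pi(z)=c+kz+\frac\lambda2z^2$. The $A_+$ components of (\ref{A2}) for $X=W$, of (\ref{A8}), and of $\sL R=\lambda R$ are
\begin{equation}\label{A10}
 A_+W_0=(k+\lambda z)W_++4\sigma Z,\qquad Z(\sE R)=W_0-\pi W_+-4\sigma zZ,\qquad A_+Z=\pi R(A_+,A_+).
\end{equation}
We shall use the following remark: \emph{if $Y_\pm=\Xi=0$, then $R=0$}. Indeed, $\Xi=\zeta_\lambda\cdot Y$ and $\zeta_\lambda\cdot\eta=c-\frac\lambda2z^2\not\equiv0$, so $Y=0$. Then $R(A_\pm,A_\pm)=0$ by (\ref{A10}), and $R(A_+,A_-)=0$ because $R$ is trace-free.

\medskip\noindent\emph{The case $\lambda\neq0$.} By (\ref{A6}), the identities (\ref{A9}) say that $I\sE=\sT I$. Let $\sE R=ER$ with $R\neq0$. Eliminating $Z$ from (\ref{A10}) gives
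\begin{equation}\label{A11}
 (E+4\sigma z)A_+W_0-4\sigma W_0=\big(2\sigma\lambda z^2+E\lambda z+Ek-4\sigma c\big)W_+ .
\end{equation}
If $W_0$ vanished, so would $W_\pm$, then $Y_\pm$ by (\ref{A10}), and $\Xi$ by (\ref{A9}). The remark would give $R=0$. Hence $W_0\ne0$ and $\Theta\ne0$. The kernel of $I$ is finite-dimensional and invariant under $\sE$, and contains no eigenvector, so it is zero. Moreover, $E$ is an eigenvalue of $\sT$, which is (\ref{Quadratic}). The polynomial on the right of (\ref{A11}) is then $2\sigma\lambda F$, and (\ref{A6}) turns (\ref{A11}) into
\begin{equation}\label{A12}
 -6\sigma F\,W_+=F'A_+\Theta-F''\Theta .
\end{equation}

\medskip\noindent\emph{The case $\lambda=0$.} Now $W_0$ vanishes on $\mathcal E_0$. So (\ref{A9}) and (\ref{A10}) give $k\Theta=12\sigma\Xi$ and $kW_+=-4\sigma Z$. If $k=0$, the remark shows that $R=0$. If $k\neq0$, put $E=4\sigma c/k$, which is the relation (\ref{C2}). Then $Z(\sE R)=EZ$ and $\Xi(\sE R)=E\Xi$, so $\sE R=ER$ by the remark. By (\ref{A2}), (\ref{A6}) and (\ref{A7}),
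$$
D\Xi=(\sigma z^2+j)Y+\zeta\times\big(R\zeta+\tfrac12\eta\times W\big),\qquad 8\sigma R\zeta=(E+2)W+\tfrac23D\Theta .
$$
The $A_+$ component of the first relation is thus
$$
\tfrac23\big((kz+c)A_+\Theta-k\Theta\big)=-\big(2k(\sigma z^2+j)+4\sigma cz+c(E+2)\big)W_+ ,
$$
which is again (\ref{A12}). If $\Theta=0$, then $W_\pm=Y_\pm=\Xi=0$, so $R=0$. Since $k\Theta=12\sigma\Xi$, this also shows that $I$ is injective.

\medskip In both cases, $\sH R=\Lambda R$, and the divergence of (\ref{A7}) gives, with (\ref{A6}),
$$
-D^2\Theta+12\sigma\,\zeta\cdot W=\Lambda\Theta .
$$
We substitute (\ref{A3}), (\ref{A12}) and its mirror image, and $6\sigma W_0=-\lambda\Theta$. The result is (\ref{Master}). \fin

\begin{thebibliography}{99}
\bibitem{AMPW} L. Andersson, S. Ma, C. Paganini, B. F. Whiting, \emph{Mode stability on the real axis}, J. Math. Phys. 58 (2017).
\bibitem{CT} M. Casals, R. Teixeira da Costa, \emph{Hidden spectral symmetries and mode stability of subextremal Kerr(-de Sitter) black holes}, Comm. Math. Phys. 394 (2022).
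\bibitem{CLMR} A. Castro, J. M. Lapan, A. Maloney, M. J. Rodriguez, \emph{Black hole scattering from monodromy}, Class. Quantum Grav. 30 (2013).
\bibitem{CPWZ} M. Cveti\v{c}, C. N. Pope, B. F. Whiting, H. Zhang, \emph{Mode stability for massless scalars in five-dimensional black hole backgrounds}, arXiv:2207.01653.
\bibitem{DRS} M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III}, Ann. of Math. 183 (2016).
\bibitem{DK} T. Daud\'e, N. Kamran, \emph{Local energy decay of massive Dirac fields in the 5D Myers-Perry metric}, Class. Quantum Grav. 29 (2012).
\bibitem{DFMSE} \'O. J. C. Dias, P. Figueras, R. Monteiro, J. E. Santos, R. Emparan, \emph{Instability and new phases of higher-dimensional rotating black holes}, Phys. Rev. D 80 (2009).
\bibitem{DHS} \'O. J. C. Dias, G. S. Hartnett, J. E. Santos, \emph{Quasinormal modes of asymptotically flat rotating black holes}, arXiv:1402.7047.
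\bibitem{ER} R. Emparan, H. S. Reall, \emph{Black holes in higher dimensions}, Living Rev. Relativ. 11 (2008).
\bibitem{FKKS} V. P. Frolov, P. Krtou\v{s}, D. Kubiz\v{n}\'ak, J. E. Santos, \emph{Massive vector fields in rotating black-hole spacetimes: separability and quasinormal modes}, Phys. Rev. Lett. 120 (2018).
\bibitem{FK} V. P. Frolov, D. Kubiz\v{n}\'ak, \emph{Hidden symmetries of higher-dimensional rotating black holes}, Phys. Rev. Lett. 98 (2007).
\bibitem{GG} M. Giorgi, A. Grassi, \emph{On mode stability via Seiberg-Witten theory}, arXiv:2612.02455.
\bibitem{GK} F. Gray, D. Kubiz\v{n}\'ak, \emph{Homogeneous symmetry operators in Kerr-NUT-AdS spacetimes}, arXiv:2401.03553.
\bibitem{HHV} D. H\"afner, P. Hintz, A. Vasy, \emph{Linear stability of slowly rotating Kerr black holes}, Invent. Math. 223 (2021).
\bibitem{IK} A. Ishibashi, H. Kodama, \emph{Stability of higher-dimensional Schwarzschild black holes}, Prog. Theor. Phys. 110 (2003), 901--919.
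\bibitem{KI} H. Kodama, A. Ishibashi, \emph{A master equation for gravitational perturbations of maximally symmetric black holes in higher dimensions}, Prog. Theor. Phys. 110 (2003), 701--722.
\bibitem{Lu1} O. Lunin, \emph{Maxwell's equations in the Myers-Perry geometry}, arXiv:1708.06766.
\bibitem{Lu2} O. Lunin, \emph{Gravitational waves in the Myers-Perry geometry}, arXiv:2510.14417.
\bibitem{Mar} P. Martini, \emph{The Maxwell equations on Myers-Perry spacetimes: the Schwarzschild-Tangherlini case}, arXiv:2612.00023.
\bibitem{Me} R. B. Melrose, \emph{Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces}, in Spectral and Scattering Theory, Dekker, 1994.
\bibitem{Mi} Y. Michishita, \emph{First order symmetry operators for the linearized field equation of metric perturbations}, arXiv:1909.12439.
\bibitem{MS} K. Murata, J. Soda, \emph{Stability of five-dimensional Myers-Perry black holes with equal angular momenta}, arXiv:0803.1371.
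\bibitem{MP} R. C. Myers, M. J. Perry, \emph{Black holes in higher dimensional space-times}, Ann. Phys. 172 (1986).
\bibitem{Ol} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem{Pe} P.-B. Peters, \emph{Price's law for scalar waves on 1+4 dimensional subextremal Myers-Perry spacetimes}, arXiv:2610.33812.
\bibitem{Sa} J. E. Santos, \emph{Separation of gravitational perturbations of singly spinning Myers-Perry black holes}, arXiv:2610.18956.
\bibitem{SY} M. Shibata, H. Yoshino, \emph{Nonaxisymmetric instability of rapidly rotating black hole in five dimensions}, Phys. Rev. D 81 (2010).
\bibitem{THY} M. Tsuchiya, T. Houri, C.-M. Yoo, \emph{The first order symmetry operator on gravitational perturbations in the 5-dimensional Myers-Perry spacetime with equal angular momenta}, arXiv:2011.03973.
\bibitem{Va} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr-de Sitter spaces}, Invent. Math. 194 (2013).
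\bibitem{Wh} B. F. Whiting, \emph{Mode stability of the Kerr black hole}, J. Math. Phys. 30 (1989).
\bibitem{Wu} S.-Q. Wu, \emph{Separability of the massive Dirac's equation in 5-dimensional Myers-Perry black hole geometry and its relation to a rank-three Killing-Yano tensor}, arXiv:0807.2114.
\bibitem{ZL} J.-K. Zhao, H.-D. Lyu, \emph{Separation of gravitational perturbations of Myers-Perry black holes}, arXiv:2611.21591.
\bibitem{Zw} M. Zworski, \emph{Resonances for asymptotically hyperbolic manifolds: Vasy's method revisited}, J. Spectr. Theory 6 (2016).
\end{thebibliography}

\end{document}
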